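# Stable blowup for the Yang–Mills heat flow without symmetry in dimensions five to nine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Weinkove's self-similar solution of the Yang–Mills heat flow is nonlinearly asymptotically stable in every dimension $5\le d\le 9$, under all smooth perturbations that are small in $L^\infty$. No symmetry or decay is assumed. The same singularity forms from an open set of connections on every $SO(d)$-bundle over every closed Riemannian $d$-manifold. The main step is a determination, by hand, of the whole nonpositive spectrum of the linearized operator.

## 1. Introduction

The Yang–Mills heat flow is
$$\partial_tA=-D_A^*F_A. \tag{1.1}$$
On $\mathbb R^d$, data and solutions are taken smooth, with all derivatives bounded on compact time intervals. Local existence and uniqueness follow from DeTurck's trick (see [St]). Gauge transformations act by $u\cdot A=uAu^{-1}-du\,u^{-1}$.

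Throughout, $5\le d\le9$. Write $x\wedge y=xy^{\mathsf T}-yx^{\mathsf T}\in\mathfrak{so}(d)$ and set
$$W_\kappa=\frac{x\wedge dx}{a|x|^2+b\kappa^2},\qquad a=\sqrt{\frac{d-2}{8}},\qquad b=3(d-2)-2a(d+2)>0,\qquad W=W_1 .$$
Weinkove [We] found that $W_{\sqrt{T-t}}$ solves (1.1). There are no equivariant shrinking solitons for $d\ge10$ [BW].

### Previous results

- Donninger and Schörkhuber [DS] proved nonlinear stability for $d=5$ under *equivariant* perturbations that are small in a Sobolev norm.
- Glogić and Schörkhuber [GS] extended this to $5\le d\le9$, again for equivariant perturbations.
- Kim and Lee [KL] constructed a finite-codimensional family of non-equivariant solutions on $\mathbb R^d$ that converge to the soliton modulo gauge. They did not determine the unstable spectrum.
- Greilhuber and Wallauch [GW] recently proved *linear* mode stability without symmetry for $d=5$, with the aid of computer algebra.

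### Results

Given a point $p$ and a time $T$, put
$$\kappa=\kappa(t)=\sqrt{T-t},\qquad \hat r=\hat r(x,t)=\min\{1,\operatorname{dist}(x,p)+\kappa\}.$$

**Theorem A.** *There are $\omega\in(0,\frac12)$ and $\varepsilon_0,C>0$ with the following property. Let $A_0$ be an $\mathfrak{so}(d)$-connection on $\mathbb R^d$ with $\varepsilon:=\|A_0-W\|_{L^\infty}\le\varepsilon_0$. Then there are $T>0$, $p\in\mathbb R^d$ and $R\in SO(d)$, with $|T-1|+|p|+|R-1|\le C\varepsilon$, such that the solution of (1.1) with data $A_0$ exists on $[0,T)$ and*
$$\big|\partial_x^k\big(A(t,x)-R\,W_{\kappa}(x-p)R^{-1}\big)\big|\le C_k(A_0)\,\hat r^{\,2\omega-1-k}\qquad(k\ge0).$$
*Moreover, there are gauge transformations $u(t)$ with $\|u(t)-1\|_{L^\infty}\le C\varepsilon$ and*
$$\kappa\,\|u(t)^{-1}\cdot A(t)-W_\kappa(\cdot-p)\|_{L^\infty}\le C\varepsilon\,(T-t)^\omega .$$

The first estimate involves no change of gauge. It shows that the blowup is of Type I and that $A$ extends smoothly to $t=T$ away from $p$. It also gives the final profile
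$$A(T,p+x)=R\,\frac{x\wedge dx}{a|x|^2}\,R^{-1}+O(|x|^{2\omega-1}).$$

For the second theorem, let $(M,g)$ be a closed Riemannian $d$-manifold with a principal $G$-bundle, where $G$ is a compact matrix group with Lie algebra $\mathfrak{so}(d)$. Fix $o\in M$ and $\ell>0$ with $5\ell<\operatorname{inj}M$. Fix an orthonormal frame and a trivialization of the bundle over $B(o,5\ell)$, and a connection $A^{\rm ref}$ on $M$ that is trivial on $B(o,4\ell)$. We also allow $M=\mathbb R^d$, with the standard frame and $A^{\rm ref}=0$.

Fix $\chi\in C_c^\infty(B_{2\ell})$ with $\chi=1$ on $B_\ell$. In the normal coordinates $x=x_p$ that the frame determines at $p\in B(o,\ell)$, define
$$\mathbf W_{p,\kappa,R}=A^{\rm ref}+\chi(x)\,R\,W_\kappa(x)R^{-1},\qquad \mathbf W_{p,\kappa}=\mathbf W_{p,\kappa,1}.$$

**Theorem B.** *There are $\omega\in(0,\frac12)$ and $\varepsilon_0,C>0$ with the following property. Suppose $0<\lambda\le\varepsilon\le\varepsilon_0$ and $\lambda\|A_0-\mathbf W_{o,\lambda}\|_{L^\infty}\le\varepsilon$. Then there are $T$, $p$ and $R\in G$, with*
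$$|\lambda^{-2}T-1|+\lambda^{-1}\operatorname{dist}(p,o)+|R-1|\le C\varepsilon,$$
*such that the solution of (1.1) with data $A_0$ exists on $[0,T)$ and*
$$|\nabla^k(A(t)-\mathbf W_{p,\kappa,R})|\le C_k(A_0,\lambda)\,\hat r^{\,2\omega-1-k}\qquad(k\geq 0), \tag{1.2}$$
*where $\nabla$ is induced by $g$ and $A^{\rm ref}$. Moreover, there are gauge transformations $u(t)$ with $\|u(t)-1\|_{L^\infty}\le C\varepsilon$ and*
$$\kappa\,\|u(t)^{-1}\cdot A(t)-\mathbf W_{p,\kappa}\|_{L^\infty}\le C\varepsilon\,(1-t/T)^\omega. \tag{1.3}$$

Thus on every such bundle, a nonempty $C^0$-open set of smooth connections develops a single Type I singular point modelled on $W$.

Both theorems rest on a spectral result. Let $d\gamma=e^{-|y|^2/4}dy$, let $F$ be the curvature of $W$, and put $(\mathfrak F\alpha)_k=[F_{jk},\alpha_j]$. In similarity variables the linearized DeTurck flow is $\partial_\tau\alpha=-H\alpha$, where
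$$H=-\nabla^W_j\nabla^W_j+\tfrac12\,y\cdot\nabla^W+\tfrac12+2\mathfrak F .$$
This is a symmetric first-order perturbation, with bounded coefficients, of the Ornstein–Uhlenbeck operator. It is therefore self-adjoint on $L^2_\gamma$, with compact resolvent and form domain $H^1_\gamma$.

**Theorem C.** *The only nonpositive eigenvalues of $H$ are $-1$, with eigenspace $\mathbb R\,\iota_yF$, and $-\frac12$, with eigenspace $\{\iota_eF:e\in\mathbb R^d\}$.*

Let $\omega_*$ be the least positive eigenvalue of $H$, which we do not compute. Any $\omega\in(0,\min\{\omega_*,\frac12\})$ works in Theorems A and B.

Finally, let $G$ be a compact group whose Lie algebra $\mathfrak g$ contains $\mathfrak{so}(d)$, and regard $W$ as $\mathfrak g$-valued.

**Theorem D.**

*(a) If the complexification of $\mathfrak g/\mathfrak{so}(d)$ is a sum of trivial and (half-)spin modules, then Theorems A, B and C hold for $G$, with $R\in G$. This covers $Sp(N)$, $N\ge2$, for $d=5$, and $SU(N)$, $N\ge4$, for $d=6$.*

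*(b) For the standard inclusion $\mathfrak{so}(d)\subset\mathfrak{so}(d+1)$, the operator $H$ has an additional unstable mode.*

**What is new.** To my knowledge, Theorems A, B and D are new in every dimension, including $d=5$, and Theorem C is new for $6\le d\le9$. For $d=5$, Theorem C is the theorem of [GW]. Our proof of it is different and uses no computer.

**Credit for methods.** The symmetry modes are known [CZ, KS, KL]. Decomposing $H$ into representations is also the starting point of [GW]. The Casimir description of the Jacobi operator of a canonical connection is classical [La]. The nonlinear argument adapts the shooting method of [BK, MZ], and uses Kato's inequality as in [KL].

The main new device is to impose a Coulomb gauge on each sphere $|y|=\mathrm{const}$. All but five representations are then handled by one inequality, and the two that contain symmetry modes admit exact comparison functions.

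## 2. Proof of Theorem C

We use $\langle X,Y\rangle=-\frac12\operatorname{tr}XY$ on $\mathfrak{so}(d)$, and write
$$n=d-1,\qquad m=d-2\in\{3,\dots,7\}.$$

### 2.1 Gauge invariance and symmetry modes

Let $D=D_W$, and let $D^\dagger=D^*+\frac12\iota_y$ be its formal adjoint in $L^2_\gamma$. The soliton equation is $D^\dagger F=0$. The linearization of $A\mapsto D_A^*F_A+\frac12\iota_yF_A$ at $W$ is $\mathcal S=D^\dagger D+\mathfrak F$. The Weitzenböck formula and the soliton equation give
$$H=\mathcal S+DD^\dagger,\qquad \mathcal S D\xi=[D^\dagger F,\xi]=0,\qquad D^\dagger\mathcal S=0 .$$
The quadratic form
$$Q(\alpha)=\int\big(|D\alpha|^2+\langle\mathfrak F\alpha,\alpha\rangle\big)\,d\gamma$$
of $\mathcal S$ is continuous on $H^1_\gamma$. It is unchanged by adding $D\xi$ with $\xi\in C_c^\infty$.

For $z=(z_0,z')\in\mathbb R\times\mathbb R^d$, let $W^z_j(y)=(1+z_0)W_j((1+z_0)y+z')$. Since $\iota_yW=0$, we have, uniformly in $y$,
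$$W^z=W+z_0\,\iota_yF+\iota_{z'}F+D(\iota_{z'}W)+O(|z|^2). \tag{2.1}$$
The connection $A=W^z$ solves $D_A^*F_A+\frac12\iota_XF_A=0$ with $X=(1+z_0)((1+z_0)y+z')$. Differentiating in $z$ gives
$$\mathcal S\,\iota_yF=-\iota_yF,\qquad \mathcal S\,\iota_{z'}F=-\tfrac12\iota_{z'}F.$$
Both forms lie in $\ker D^\dagger$, because $D^\dagger F=0$ and $F$ is antisymmetric. So they are eigenfunctions of $H$. They span a space of dimension $d+1$, because $F_{jk}(0)=\frac2b\,e_j\wedge e_k$.

Let $\mathcal N$ be the sum of the eigenspaces of $H$ with nonpositive eigenvalue. It remains to prove $\dim\mathcal N\le d+1$.

**Lemma 1.** *Let $\alpha\in\mathcal N$. Then $D^\dagger\alpha=0$ and $Q(\alpha)\le0$. If $\alpha=D\xi$ on $\mathbb R^d\setminus\{0\}$ for some $\xi$ smooth there, then $\alpha=0$.*

*Proof.* Suppose first that $H\alpha=\lambda\alpha$ with $\lambda\le0$. Then $\varphi=D^\dagger\alpha$ is smooth, lies in $L^2_\gamma$, and satisfies $D^\dagger D\varphi=\lambda\varphi$. For standard cutoffs $\chi_j\to1$,
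$$\|D(\chi_j\varphi)\|_\gamma^2=\lambda\|\chi_j\varphi\|_\gamma^2+\big\||d\chi_j|\varphi\big\|_\gamma^2 .$$
Hence $D\varphi=0$, and $\|\varphi\|^2_\gamma=\langle\alpha,D\varphi\rangle_\gamma=0$. The first two claims follow.

Now let $\alpha\in\mathcal N$ with $\alpha=D\xi$. Then $\partial_r\xi=\alpha(\partial_r)$, so $\xi$ and $d\xi$ are bounded near $0$. The weight $\varpi=r^{d-1}e^{-r^2/4}$ satisfies $\varpi\le-\varpi'$ for $r$ beyond some $r_1$. Thus, on each ray,
$$\int_{r_1}^{r_2}|\xi|^2\varpi\,dr\le|\xi(r_1)|^2\varpi(r_1)+2\int_{r_1}^{r_2}|\xi||\partial_r\xi|\,\varpi\,dr .$$
It follows that $\xi\in H^1_\gamma$, and $\|\alpha\|_\gamma^2=\langle\xi,D^\dagger\alpha\rangle_\gamma=0$. ∎

### 2.2 Polar coordinates

Write $y=r\nu$ with $r=e^s$ and $\nu\in S=S^n$. Let $\theta=\nu\wedge d\nu$. Then $W=h\theta$, and we set
$$h=\frac{r^2}{ar^2+b},\qquad w=1-h,\qquad q=h_s=-w_s=2h(1-ah)>0 .$$
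Since $\frac12<a<1$, the function $w$ decreases from $1$ to $1-1/a\in(-1,0)$. So $|w|<1$, and $w$ has exactly one zero $s_0$, which is simple. Also $q\le1/(2a)$, that is,
$$mq^2\le2. \tag{2.2}$$
Put $\rho=r^{d-4}e^{-r^2/4}$ and $\mathcal D=\rho^{-1}\partial_s\rho\,\partial_s=\partial_s^2+(d-4-r^2/2)\partial_s$. The soliton equation becomes
$$\mathcal Dw=m\,w(w^2-1). \tag{2.3}$$
This can be checked directly from $r^2(1-ah)=bh$, $8a^2=m$ and $b=3m-2a(m+4)$.

At $\nu\in S$ we split
$$\mathfrak{so}(d)=\mathfrak p\oplus\mathfrak k,\qquad \mathfrak p=\nu\wedge T_\nu S,\qquad \mathfrak k=\mathfrak{so}(T_\nu S).$$
Let $\Omega^j$ be the space of smooth $\mathfrak{so}(d)$-valued $j$-forms on $S$. In the rest of this section $|\cdot|$ and $(\cdot,\cdot)$ refer to $L^2(S)$.

Let $\Theta=\operatorname{ad}\theta$. It exchanges $\mathfrak p$ and $\mathfrak k$. For a parameter $w\in[-1,1]$, consider the connection $D_w=d+(1-w)\Theta$ on $S$. Then $D_1$ is trivial, and $D_0$ is the Levi-Civita connection of $\mathfrak p\oplus\mathfrak k\cong TS\oplus\Lambda^2TS$. The curvature of $D_w$ is $(X,Y)\mapsto(1-w^2)X\wedge Y$.

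In an orthonormal frame of $TS$, set $(\mathfrak F_0\beta)_j=\sum_i[e_i\wedge e_j,\beta_i]$. Define
$$\Delta_w=D_w^*D_w\ \text{ on }\Omega^0,\qquad J_w=D_w^*D_w+D_wD_w^*+(1-w^2)\mathfrak F_0\ \text{ on }\Omega^1 .$$
For $|w|<1$, the operator $D_w$ is injective on $\Omega^0$. Indeed, a parallel section commutes with the curvature, hence with $\mathfrak k$, and so vanishes.

The group $O(d)$ acts simultaneously on $\mathbb R^d$ and on $\mathfrak{so}(d)$. This action fixes $W$ and commutes with all the operators above. For an irreducible representation $U$, we call the $U$-isotypic component *the sector $U$*. The sectors $\Omega^j_U$ are finite-dimensional.

Let $\alpha$ be a smooth 1-form on $\mathbb R^d\setminus\{0\}$ in the sector $U$, with tangential part $\alpha^S(s)\in\Omega_U^1$. Put $\xi(s)=\Delta_w^{-1}D_w^*\alpha^S(s)$, where $w=w(s)$. Then
$$\alpha-D\xi=\phi(s)\,ds+\beta(s),\qquad D_w^*\beta=0. \tag{2.4}$$
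The pair $(\phi,\beta)$ depends on $\alpha$ locally in $s$, and $\beta(s)$ depends only on $\alpha^S(s)$.

**Lemma 2.** *If $\alpha$ has compact support in $\mathbb R^d\setminus\{0\}$, then*
$$Q(\alpha)=\int_{\mathbb R}\Big(|\beta_s|^2+(J_w\beta,\beta)+(\Delta_w\phi,\phi)+4q\,(\Theta\phi,\beta)\Big)\rho\,ds. \tag{2.5}$$

*Proof.* The section $\xi$ has compact support, so $Q(\alpha)=Q(\phi\,ds+\beta)$. The mixed component of the curvature is $F(\partial_s,\cdot)=q\theta$. Hence
$$Q(\alpha)=\int\Big(|\beta_s-D_w\phi|^2+|D_w\beta|^2+(1-w^2)(\mathfrak F_0\beta,\beta)+2q(\Theta\phi,\beta)\Big)\rho\,ds .$$
Differentiating $D_w^*\beta=0$ gives $D_w^*\beta_s=-q\,\Theta^*\beta$. Therefore $-2(\beta_s,D_w\phi)=2q(\Theta\phi,\beta)$, and (2.5) follows. ∎

### 2.3 The operators on the sphere

We use the following standard facts (see [FH]). The Casimir operator $-\sum_{i<j}(e_i\wedge e_j)^2$ of $\mathfrak{so}(d)$ acts by $\sum_i l_i(l_i+d-2i)$ on the representation of highest weight $(l_1,l_2,\dots)$. If $l_1\ge2$, this is at least $2d=2m+4$. We call such sectors *high*.

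The remaining irreducible representations of $O(d)$ are the $\Lambda^k\mathbb R^d$, $0\le k\le d$, with Casimir $k(d-k)$. They are absolutely irreducible and pairwise inequivalent. The restriction of $\Lambda^k\mathbb R^d$ to the stabilizer $O(n)$ is $\Lambda^k\oplus\Lambda^{k-1}$, where $\Lambda^j=\Lambda^j\mathbb R^n$.

Let $\mathcal C$ be the Casimir of the $O(d)$-action on $\Omega^j$. Let $\mathcal K$ be the pointwise $\mathfrak k$-Casimir on $T^*S\otimes\mathfrak{so}(d)$, and let $c$ be the $\mathfrak k$-Casimir of the factor $\mathfrak{so}(d)$ alone. Put $P=\Theta^*\Theta$. The adjoint representation has Casimir $c+P=2m$. Hence
$$c=m,\quad P=m\quad\text{on }\mathfrak p;\qquad\qquad c=2m-2,\quad P=2\quad\text{on }\mathfrak k .$$
Under $O(n)$,
$$T^*S\otimes\mathfrak p=\Lambda^0\oplus\Lambda^2\oplus S^2_0,\qquad T^*S\otimes\mathfrak k=\Lambda^1\oplus\Lambda^3\oplus[2,1].$$
With $Z:=3m-\mathcal K$ we have:

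| fibre type | $\Lambda^0$ | $\Lambda^2$ | $S_0^2$ | $\Lambda^1$ | $\Lambda^3$ | $[2,1]$ |
|---|---|---|---|---|---|---|
| values in | $\mathfrak p$ | $\mathfrak p$ | $\mathfrak p$ | $\mathfrak k$ | $\mathfrak k$ | $\mathfrak k$ |
| $\mathcal K$ | $0$ | $2m-2$ | $2m+2$ | $m$ | $3m-6$ | $3m$ |
| $Z$ | $3m$ | $m+2$ | $m-2$ | $2m$ | $6$ | $0$ |

**Lemma 3.** *We have*
$$\Delta_w=\mathcal C-c+wY_0+w^2P,\qquad J_w=\mathcal C-c+wY_1+w^2Z,$$
*where $Y_0,Y_1$ are independent of $w$ and exchange $\mathfrak p$-valued and $\mathfrak k$-valued forms.*

*Proof.* At $\nu$, the rotations $\nu\wedge e_i$ act by Levi-Civita parallel transport along unit-speed geodesics, and the rotations in $\mathfrak k$ act on the fibre. So the rough Laplacian $\nabla_0^*\nabla_0$ equals $\mathcal C-c$ on $\Omega^0$ and $\mathcal C-\mathcal K$ on $\Omega^1$.

Expanding the Casimir of a tensor product gives $\mathcal K=m+c+2\mathfrak F_0$. The Weitzenböck formula on $S$ gives
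$$J_w=\nabla_w^*\nabla_w+m+2(1-w^2)\mathfrak F_0,\qquad \nabla_w=\nabla_0-w\Theta .$$
Expand in $w$ and use $P-2\mathfrak F_0=3m-\mathcal K$. ∎

The involution that equals $-1$ on $\mathfrak p$ and $1$ on $\mathfrak k$ preserves sectors, and conjugates $(\Delta_w,J_w)$ to $(\Delta_{-w},J_{-w})$. So lower bounds need only be proved for $0\le w\le1$. For these we use the following consequences of Lemma 3:
$$\Delta_w=w\Delta_1+(1-w)(\mathcal C-c-wP),\qquad J_w=wJ_1+(1-w)(\mathcal C-c-wZ). \tag{2.6}$$
Here $\Delta_1$ and $J_1$ are the ordinary Hodge Laplacians of $S^n$, acting componentwise. Thus $J_1\ge n$, and $\Delta_1\ge n$ on the orthogonal complement of the constants. The constants lie in the sector $\Lambda^2\mathbb R^d$.

### 2.4 Positivity

**Proposition 4.** *For each sector $U$ there are nonnegative quadratic forms $E_s$ on $\Omega_U^0\oplus(\Omega^1_U\cap\ker D_{w(s)}^*)$, positive definite for $s\ne s_0$, with the following property. Let $\alpha$ be as in Lemma 2. If $U=\Lambda^0\mathbb R^d$ or $U=\Lambda^1\mathbb R^d$, assume also that $\beta(s_0)=0$. Then*
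$$Q(\alpha)\ge\int E_s(\phi,\beta)\,\rho\,ds .$$

*Proof.* **High sectors.** Here $\mathcal C\ge2m+4$. Let $0\le w\le1$. Since $c+P=2m$ and $n\ge4$, formula (2.6) gives $\Delta_w\ge4$.

By the table, $Z\le3m$ on $\mathfrak p$-valued forms and $Z\le2m$ on $\mathfrak k$-valued forms. So by (2.6), $J_w-3$ is bounded below by the operator that acts on these two subspaces by
$$(m+1)-3(m+1)w+3mw^2\qquad\text{and}\qquad 3-(m+5)w+2mw^2 .$$
The discriminants are $3(m+1)(3-m)$ and $(m-7)^2-24$. Both are nonpositive for $3\le m\le7$. Hence $J_w\ge3$.

By (2.2) and $P\le m$, the integrand of (2.5) is at least
$$3|\beta|^2+4|\phi|^2-4\sqrt2\,|\phi||\beta|\ \ge\ \tfrac12\big(|\phi|^2+|\beta|^2\big).$$

**The sectors $\Lambda^k\mathbb R^d$.** By Frobenius reciprocity and the table, the multiplicities of $\Lambda^k\mathbb R^d$ in $(\Omega^0,\Omega^1)$ are
$$(0,1),\quad(1,2),\quad(2,2),\quad(1,2),\quad(0,1)\qquad\text{for }k=0,1,2,3,4,$$
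and $(0,0)$ for $k\ge5$.

*Case $k=2$.* The injective map $D_w:\Omega^0_U\to\Omega^1_U$ is onto, so $\beta=0$. Take $E_s=(\Delta_w\phi,\phi)$.

*Case $k=4$.* Here $\phi=0$, $\mathcal C=4m-8$, and $\beta$ has fibre type $\Lambda^3$. Lemma 3 gives $J_w=2m-6+6w^2$. Take $E_s=6w^2|\beta|^2$.

*Case $k=0$.* We use the following identity. Suppose $\psi$ is smooth and its only zero is a simple zero at $s_0$. Suppose $f\in C_c^\infty(\mathbb R)$ is vector-valued and $f(s_0)=0$. Then $f/\psi$ is smooth, and integration by parts gives
$$\int\Big(|f_s|^2+\frac{\mathcal D\psi}{\psi}|f|^2\Big)\rho\,ds=\int\psi^2\,|(f/\psi)_s|^2\rho\,ds\ge0. \tag{2.7}$$
In this sector $\phi=0$, and by (2.3),
$$J_w=-m+3mw^2=\frac{\mathcal Dw}{w}+2mw^2 .$$
Apply (2.7) with $\psi=w$, and take $E_s=2mw^2|\beta|^2$.

*Coordinates for $k=1,3$.* The space $\Omega_U^0$ is irreducible. It is $\mathfrak p$-valued for $k=1$ and $\mathfrak k$-valued for $k=3$. On it, $\Delta_0$ and $P$ are positive scalars.

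The maps $D_0/\sqrt{\Delta_0}$ and $-\Theta/\sqrt P$ are equivariant isometries $\Omega_U^0\to\Omega_U^1$. Their images are orthogonal, since one is $\mathfrak p$-valued and the other is $\mathfrak k$-valued. They therefore identify $\Omega_U^1$ with $\Omega_U^0\otimes\mathbb R^2$. In these coordinates $D_w=(\sqrt{\Delta_0},\,w\sqrt P)^{\mathsf T}$, and $J_w$ is a symmetric $2\times2$ matrix.

Lemma 3 gives the diagonal entries of this matrix, and shows that the off-diagonal entry is a constant times $w$. The constant is determined by the identity $J_1D_1=D_1\Delta_1$.

*Case $k=3$.* Here $\mathcal C=3m-3$ and $\Delta_w=m-1+2w^2=:\mu\ge2$. We obtain
$$D_w=\begin{pmatrix}\sqrt{m-1}\\ \sqrt2\,w\end{pmatrix},\qquad J_w=\begin{pmatrix}m-1+6w^2&-2\sqrt{2(m-1)}\,w\\-2\sqrt{2(m-1)}\,w&2m-3+(m+2)w^2\end{pmatrix}.$$
The kernel of $D_w^*$ corresponds to the unit vector $e=\mu^{-1/2}(-\sqrt2\,w,\sqrt{m-1})^{\mathsf T}$, and
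$$\mu\,(J_we,e)=(m-1)(2m-3)+(m-1)(m+12)w^2+12w^4\ge3\mu .$$
By (2.2) and $P=2$, the integrand of (2.5) is at least $3|\beta|^2+2|\phi|^2-\frac8{\sqrt3}|\phi||\beta|$. Since $64/3<24$, this dominates a positive multiple of $|\phi|^2+|\beta|^2$.

*Case $k=1$.* Here $\mathcal C=m+1$ and $\Delta_w=1+mw^2=:\mu$. We obtain
$$D_w=\begin{pmatrix}1\\ \sqrt m\,w\end{pmatrix},\qquad J_w=\begin{pmatrix}1+3mw^2&-2\sqrt m\,w\\-2\sqrt m\,w&3-m+2mw^2\end{pmatrix}.$$
Write $\beta=f\otimes e$, with $f(s)\in\Omega^0_U$ and $e=\mu^{-1/2}(-\sqrt m\,w,1)^{\mathsf T}$. Then
$$(J_we,e)=3\mu+\frac{m(w^2-1)}\mu,\qquad |\beta_s|^2=|f_s|^2+\frac{mq^2}{\mu^2}|f|^2,\qquad(\Theta\phi,\beta)=-\sqrt{\frac m\mu}\,(\phi,f).$$
After completing the square in $\phi$, the integrand of (2.5) equals
$$|f_s|^2+\Big(\frac{m(w^2-1)}\mu-\frac{3mq^2}{\mu^2}\Big)|f|^2+E_s,\qquad E_s:=3\mu|f|^2+\mu\,\big|\phi-2\sqrt m\,q\,\mu^{-3/2}f\big|^2 .$$
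Take $\psi=w/\sqrt{1+mw^2}$. Its first two derivatives with respect to $w$ are $\mu^{-3/2}$ and $-3mw\mu^{-5/2}$. So (2.3) and the chain rule give
$$\frac{\mathcal D\psi}\psi=\frac{m(w^2-1)}\mu-\frac{3mq^2}{\mu^2}.$$
Now (2.7) gives the claim. ∎

### 2.5 Conclusion

The space $\mathcal N$ is $O(d)$-invariant, so it is the sum of its sectors. Let $\alpha\in\mathcal N$ lie in the sector $U$. If $U=\Lambda^0\mathbb R^d$ or $U=\Lambda^1\mathbb R^d$, assume $\beta(s_0)=0$. This amounts to $1$, respectively $d$, linear conditions.

Choose standard radial cutoffs $\chi_j\in C_c^\infty(\mathbb R^d\setminus\{0\})$ equal to $1$ on $1/j\le r\le j$. Since $\alpha$ is smooth and $d>2$, we have $\chi_j\alpha\to\alpha$ in $H^1_\gamma$. Proposition 4, applied to $\chi_j\alpha$, and Lemma 1 give
$$\int_{-\log j}^{\log j}E_s(\phi,\beta)\,\rho\,ds\le Q(\chi_j\alpha)\longrightarrow Q(\alpha)\le0 .$$
Hence $\phi=\beta=0$. By (2.4), $\alpha=D\xi$ on $\mathbb R^d\setminus\{0\}$, and Lemma 1 gives $\alpha=0$. Therefore $\dim\mathcal N\le d+1$, which proves Theorem C. ∎

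## 3. Proof of Theorems A and B

Fix $0<\omega<\min\{\omega_*,\frac12\}$. We first choose a large constant $K$, and then take $\varepsilon_0$ small depending on $K$. In §§3.1–3.4, the constants $C$ are independent of $K$, $\lambda$, $\varepsilon$ and $A_0$.

Let $\Pi$ be the orthogonal projection onto $\mathcal N$. By Theorem C, the map
$$\mathcal Lz=\mathrm e\,z_0\,\iota_yF+\mathrm e^{1/2}\,\iota_{z'}F$$
is an isomorphism $\mathbb R^{1+d}\to\mathcal N$. Let $\mathcal B=\{z:\|\mathcal Lz\|_\gamma\le2K\varepsilon\}$. For $z\in\mathcal B$ define $T$, $p$ and the similarity time $\tau$ by
$$\sqrt T=\lambda(1+z_0),\qquad x_o(p)=\lambda z',\qquad \kappa^2=T-t=Te^{-\tau}.$$
Then $\kappa^2\le4\varepsilon^2e^{-\tau}$.

### 3.1 The DeTurck flow

Put $\bar A(t)=\mathbf W_{p,\kappa(t)}$. We solve for $\tilde A=\bar A+v$:
$$\partial_t\tilde A=-D_{\tilde A}^*F_{\tilde A}-D_{\tilde A}D_{\bar A}^*v,\qquad\tilde A(0)=A_0. \tag{3.1}$$
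Expanding gives the semilinear parabolic system
$$\partial_tv=\Delta_{\bar A}v-\operatorname{Ric}v-2\mathfrak F_{\bar A}v+v*\nabla^{\bar A}v+v*v*v+\mathcal E,\qquad \mathcal E=-D_{\bar A}^*F_{\bar A}-\partial_t\bar A. \tag{3.2}$$
Here $\Delta_{\bar A}=-(\nabla^{\bar A})^*\nabla^{\bar A}$, and $*$ denotes contractions built from the metric and the bracket. We have
$$|\nabla^k(\bar A-A^{\rm ref})|+|\nabla^k\mathcal E|\le C_k\hat r^{-1-k},\qquad|F_{\bar A}|\le C\hat r^{-2}. \tag{3.3}$$
Indeed, on $|x|\le\ell$ the connection $\bar A$ solves the Euclidean flow, and $g_{ij}=\delta_{ij}+O(|x|^2)$. So there $\mathcal E=O(|x|^2)*\nabla^{\bar A}F_{\bar A}+O(|x|)*F_{\bar A}$, with smooth coefficients. Elsewhere $\bar A-A^{\rm ref}$ and $\partial_t\bar A$ are bounded together with all derivatives.

Define the scale-invariant norms
$$\|v\|_k=\sum_{j\le k}\kappa^{1+j}\sup_M|\nabla^jv|.$$

**Lemma 5.** *There is $\eta_0>0$ such that, if $\eta:=\|v(\tau_0)\|_0+\kappa(\tau_0)^2\le\eta_0$, then the smooth solution continues to $[\tau_0,\tau_0+2]$, and there*
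$$\|v(\tau)\|_k\le C_k\,\eta\,(\tau-\tau_0)^{-k/2}.$$

*Proof.* Rescale parabolically so that $\kappa(\tau_0)=1$. The rescaled manifolds and reference connections have uniformly bounded geometry. By (3.3), the coefficients of (3.2) are uniformly bounded in every $C^k$ on this time interval, and $\mathcal E=O(\eta)$ in every $C^k$.

For $t\le1$ the reference heat semigroup satisfies $\|e^{t\Delta}f\|_\infty+t^{1/2}\|\nabla e^{t\Delta}f\|_\infty\le C\|f\|_\infty$. The nonlinearity is at least quadratic, and at most linear in $\nabla v$. So Duhamel's formula defines a contraction in the norm $\sup_t(\|v\|_\infty+t^{1/2}\|\nabla v\|_\infty)$ on a short interval of fixed length.

Iterating a fixed number of times gives the cases $k=0,1$. Interior parabolic estimates give the others. ∎

The same argument shows that on compact $\tau$-intervals of existence, $v$ depends continuously on $z$ in the supremum norm.

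The derivatives of $\mathbf W_{p,\kappa}$ with respect to $p$ and $\kappa$ are $O(\kappa^{-2})$. Hence $\|v(0)\|_0\le C(\varepsilon+|z|)\le CK\varepsilon$, and
$$\|v(\tau)\|_k\le C_kK\varepsilon\,\tau^{-k/2}\qquad(0<\tau\le2). \tag{3.4}$$

### 3.2 The equation near the singular point

In the coordinates $x=x_p$, define the compactly supported form
$$\alpha_j(\tau,y)=\kappa\,(\chi v_j)(t,\kappa y)$$
on $\mathbb R^d$. As long as $\|v\|_0\le1$, equation (3.2) gives
$$\partial_\tau\alpha=-H\alpha+\mathcal R,\qquad \mathcal R=\big(g^{ij}(\kappa y)-\delta^{ij}\big)\partial_i\partial_j\alpha+\mathcal R', \tag{3.5}$$
where
$$|\mathcal R'|\le C\|v\|_0\|v\|_1+C\kappa^2(1+|y|^2)(1+\|v\|_1).$$
The first term bounds the nonlinearity. The second bounds $\kappa^3\mathcal E$, the lower-order metric errors, and the cutoff errors. The cutoff errors are supported where $\kappa^2|y|^2\ge\ell^2$.

Since $|g^{ij}(\kappa y)-\delta^{ij}|\le C\kappa^2|y|^2$, it follows that
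$$\begin{aligned}\|\mathcal R\|_\gamma&\le C\|v\|_0\|v\|_1+C\kappa^2(1+\|v\|_2),\\ \|\Pi\mathcal R\|_\gamma&\le C\|v\|_0\|v\|_1+C\kappa^2(1+\|v\|_1).\end{aligned} \tag{3.6}$$
For the second bound, integrate by parts once against the explicit elements of $\mathcal N$.

The coordinate change satisfies $x_o=x_p+\lambda z'+O(\lambda|x_p|)$ and $\partial x_o/\partial x_p=1+O(\lambda)$. Therefore
$$\alpha(0,y)=W^z(y)-W(y)+O\big(\varepsilon(1+|y|)\big).$$
By Lemma 1, $\Pi D(\iota_{z'}W)=0$. So (2.1) gives $\Pi\alpha(0)=z_0\iota_yF+\iota_{z'}F+O(\varepsilon)$. By (3.4) and (3.6), $\|\Pi\mathcal R\|_\gamma\le CK^2\varepsilon^2\tau^{-1/2}$ for $\tau\le1$. Integrating (3.5) over $[0,1]$ yields
$$\|\zeta(1,z)-\mathcal Lz\|_\gamma\le C\varepsilon,\qquad\text{where }\ \zeta(\tau,z):=e^{\omega(\tau-1)}\Pi\alpha(\tau). \tag{3.7}$$

### 3.3 The a priori estimate

**Lemma 6.** *Suppose the solution exists on $[0,\tau_1]$, with $\tau_1\ge1$, and $\|\zeta\|_\gamma\le K\varepsilon$ on $[1,\tau_1]$. Then*
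$$\|v\|_0\le K^2\varepsilon e^{-\omega\tau}\ \text{ on }[0,\tau_1],\qquad\|\mathcal R\|_\gamma\le\varepsilon e^{-\omega\tau}\ \text{ on }[1,\tau_1].$$

*Proof.* By (3.4), the first bound holds on $[0,1]$ with an extra factor $\frac12$, if $K$ is large. We assume the first bound on $[0,\tau_2]$, where $1\le\tau_2\le\tau_1$. We then derive the second bound on $[1,\tau_2]$ and improve the first by a factor $\frac12$ there. By continuity this proves the lemma.

Let $\tau\in[1,\tau_2]$. Lemma 5 with $\tau_0=\tau-1$ gives $\|v\|_k\le C_kK^2\varepsilon e^{-\omega\tau}$. If $K^4\varepsilon_0$ is small, (3.3) and (3.6) give
$$\|\mathcal R\|_\gamma\le\varepsilon e^{-\omega\tau},\qquad|v*\nabla^{\bar A}v+v*v*v+\mathcal E|\le\varepsilon\kappa^{-3}e^{-\omega\tau}. \tag{3.8}$$

*Inner region.* Since $H\ge\omega_*>\omega$ on $\mathcal N^\perp$, Duhamel's formula from $\tau=1$ gives $\|(1-\Pi)\alpha\|_\gamma\le CK\varepsilon e^{-\omega\tau}$. Together with the hypothesis on $\zeta$, this gives $\|\alpha\|_\gamma\le CK\varepsilon e^{-\omega\tau}$.

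Let $\vartheta=2/(d+2)$. Interpolating between $L^2$ and $C^1$ on a fixed ball $|y|\le L$, we get
$$\kappa|v|\le C_LK^{2-\vartheta}\varepsilon e^{-\omega\tau}\qquad\text{where }\operatorname{dist}(\cdot,p)\le L\kappa. \tag{3.9}$$

*Outer region.* Put $\sigma=\frac12(\frac12-\omega)>0$. By (3.3), we can fix $L$, independently of $K$, so that the operator norm of $\operatorname{Ric}+2\mathfrak F_{\bar A}$ is at most $\sigma\kappa^{-2}$ where $\operatorname{dist}(\cdot,p)\ge L\kappa$. In that region, Kato's inequality and (3.8) give, weakly,
$$(\partial_t-\Delta)|v|\le\sigma\kappa^{-2}|v|+\varepsilon\kappa^{-3}e^{-\omega\tau}.$$
The spatially constant function $V=C_1K^{2-\vartheta}\varepsilon\,\kappa^{-1}e^{-\omega\tau}$ satisfies $\partial_tV=2\sigma\kappa^{-2}V$. It is therefore a supersolution if $\sigma C_1\ge1$.

By (3.4) and (3.9), we can choose $C_1$, independently of $K$, so that $V>|v|$ at $\tau=1$ and throughout the inner region. The maximum principle for bounded subsolutions gives $|v|\le V$ everywhere. It remains to choose $K$ with $C_1K^{-\vartheta}\le\frac12$. ∎

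### 3.4 Choice of the blowup time and point

For $z\in\mathcal B$, let $\tau_*(z)\in[1,\infty]$ be the first time $\tau\ge1$ at which $\|\zeta(\tau,z)\|_\gamma\ge K\varepsilon$. By (3.4) and Lemmas 5 and 6, the solution exists beyond $\tau_*$ if $\tau_*$ is finite, and for all $\tau$ otherwise.

Suppose $\tau_*<\infty$ and $\|\zeta(\tau_*)\|_\gamma=K\varepsilon$. Since $H\le-\frac12$ on $\mathcal N$, Lemma 6 gives
$$\tfrac12\,\partial_\tau\|\zeta\|_\gamma^2\ge\tfrac12K^2\varepsilon^2-K\varepsilon^2>0\qquad\text{at }\tau=\tau_* .$$
This transversality makes $\tau_*$ continuous wherever it is finite.

Suppose $\tau_*$ were finite on all of $\mathcal B$. Then $\Psi(z)=\zeta(\tau_*(z),z)$ would be a continuous map $\mathcal B\to\mathcal N\setminus\{0\}$. On $\partial\mathcal B$, estimate (3.7) with $K$ large gives $\tau_*=1$ and $\|\Psi(z)-\mathcal Lz\|_\gamma<\|\mathcal Lz\|_\gamma$. So $\Psi|_{\partial\mathcal B}$ has degree $\pm1$, which is a contradiction.

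Hence there is $z\in\mathcal B$ with $\tau_*(z)=\infty$. Fix this $z$, and absorb $K$ into the constants. Then $T$ and $p$ satisfy the bounds in Theorem B, and
$$\|v(\tau)\|_k\le C_k\,\varepsilon\,\max\{1,\tau^{-k/2}\}\,e^{-\omega\tau}\qquad(\tau>0). \tag{3.10}$$

### 3.5 Regularity away from the singular point

Let $x\ne p$, and put
$$\varrho=\tfrac12\min\{\operatorname{dist}(x,p),\sqrt T\},\qquad \eta=\varepsilon(\varrho^2/T)^\omega.$$
Rescale the cylinder $B(x,\varrho)\times[T-\varrho^2,T)$ to unit size, with time variable $t'\in[-1,0)$. By (3.3), the coefficients of (3.2) are then bounded in every $C^k$. The forcing is $O(\varrho^2)$ in every $C^k$, and $\varrho^2\le C\eta$. By (3.10), the rescaled form $v'$ satisfies
$$|v'|\le C\eta|t'|^{\omega-1/2},\qquad|\nabla v'|\le C\eta|t'|^{\omega-1}.$$
For a spatial cutoff $\varphi$ supported in the unit ball, equation (3.2) therefore gives
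$$|(\partial_{t'}-\Delta)(\varphi v')|\le C|t'|^{\omega-1}\big(\eta+|\varphi v'|\big).$$
The factor $|t'|^{\omega-1}$ is integrable. So the maximum principle and Gronwall's inequality give $|\varphi v'|\le C\eta$.

On a smaller ball, (3.2) is now a linear heat system with bounded lower-order coefficients. Interior $L^p$ and Schauder estimates give $|\nabla^kv'|\le C_k\eta$ at the centre for $-\frac12\le t'<0$.

For earlier times we use (3.10), and for $\tau\le1$ we use the smoothness of the solution. From now on constants may depend on $A_0$ and $\lambda$. We obtain
$$|\nabla^kv|\le C_k\,\hat r^{\,2\omega-1-k}\qquad\text{on }M\times[0,T). \tag{3.11}$$

### 3.6 Return to the original gauge

Let $\Xi=-D_{\bar A}^*v$, and solve $\partial_tu=u\,\Xi$ with $u(0)=1$. Set $A=u\cdot\tilde A$. By (3.1),
$$\partial_tA=u\big(\partial_t\tilde A-D_{\tilde A}\Xi\big)u^{-1}=-D_A^*F_A,\qquad A(0)=A_0 .$$
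Since $dt=\kappa^2d\tau$, estimate (3.10) gives
$$\int_0^T\sup_M|\Xi|\,dt\le C\int_0^\infty\|v\|_1\,d\tau\le C\varepsilon,$$
with $C$ independent of $A_0$ and $\lambda$. Hence $\|u(t)-1\|_{L^\infty}\le C\varepsilon$, and (1.3) is (3.10) with $k=0$. The limit $R=\lim_{t\to T}u(t,p)$ exists and satisfies $|R-1|\le C\varepsilon$.

By (3.11), $|\nabla^k\Xi|\le C_k\hat r^{\,2\omega-2-k}$. For every $\delta>0$,
$$\int_0^t\hat r(x,t')^{-2-\delta}\,dt'\le C_\delta\,\hat r(x,t)^{-\delta}.$$
Differentiate $\partial_tu=u\,\Xi$ and argue by induction on $k$, using $2\omega<1$. This gives
$$|\nabla^ku|\le C_k\hat r^{\,2\omega-k}\qquad(k\ge1).$$
We also have $|u(t,p)-R|\le C\kappa^{2\omega}$. Integrating $\nabla u$ along geodesics from $p$ then gives $|u-R|\le C\hat r^{\,2\omega}$ on $B(p,2\ell)$.

Insert these bounds, (3.3) and (3.11) into
$$A-A^{\rm ref}=u\,(\bar A-A^{\rm ref}+v)\,u^{-1}-(\nabla u)u^{-1}.$$
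This gives (1.2) and proves Theorem B. ∎

*Proof of Theorem A.* We may assume $\varepsilon>0$. Take $M=\mathbb R^d$, $o=0$ and $\lambda=\varepsilon$. The form $(1-\chi)W_\kappa$ is bounded together with all derivatives, uniformly in $\kappa$. So the rescaled data $\lambda^{-1}A_0(\cdot/\lambda)$ satisfy the hypothesis of Theorem B, with $C\varepsilon$ in place of $\varepsilon$.

The cutoff can be removed from (1.2) and (1.3), because $\hat r\le1$ and $\kappa\le C\varepsilon(1-t/T)^{1/2}$. Scaling back gives Theorem A. ∎

## 4. Proof of Theorem D

The operator $H$ splits according to the decomposition of $\mathfrak g$ into $\mathfrak{so}(d)$-modules. Lemma 1 holds for each module, with brackets replaced by the module action.

**(a)** Section 3 uses only Lemma 1, Theorem C and the compactness of $G$. So it suffices to show that $H>0$ on trivial and spin modules. On trivial modules $H\ge\frac12$.

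Let $\Sigma$ be the full complex spinor module, with the real part of its Hermitian product. Use $\mathrm{Spin}(d)$ in place of $O(d)$. No nonzero spinor is annihilated by $\mathfrak k$, so $D_w$ is injective for $|w|<1$ and Lemma 2 applies.

Each $e_i\wedge e_j$ acts with square $-\frac14$. Hence $P=n/4$, $|2\mathfrak F_0|\le m$, and $c$ is a scalar. The proof of Lemma 3 gives (2.6) with $Z=P-2\mathfrak F_0\le P+m$. Clifford multiplication by $\nu$ provides the symmetry $w\mapsto-w$. All highest weights that occur are half-integral, so there are two cases.

*Case $l_1=\frac12$.* Under $\mathrm{Spin}(n)$, the module $\mathbb R^n\otimes\Sigma$ is the sum of $\Sigma$ and modules whose highest weight has first entry $\frac32$. By Frobenius reciprocity, $\dim\Omega_U^0=\dim\Omega^1_U$. So $\beta=0$, as in the case $k=2$ of Proposition 4.

*Case $l_1\ge\frac32$.* The Casimir of $\Sigma$ is $c+P$, and raising $l_1$ from $\frac12$ to $\frac32$ adds $d$. So $\mathcal C-c\ge P+d$. Now (2.6) gives $\Delta_w\ge n$ and $J_w\ge d-m=2$. The integrand of (2.5) is therefore at least
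$$2|\beta|^2+n|\phi|^2-2q\sqrt n\,|\phi||\beta| .$$
This is positive definite, because $q^2\le\frac23$.

The argument of §2.5 now shows that $H>0$ on $\Sigma$-valued forms. The examples in (a) come from $\mathfrak{so}(5)=\mathfrak{sp}(2)\subset\mathfrak{sp}(N)$ and $\mathfrak{so}(6)=\mathfrak{su}(4)\subset\mathfrak{su}(N)$.

**(b)** We have $\mathfrak{so}(d+1)=\mathfrak{so}(d)\oplus\mathbb R^d$. Consider the $\mathbb R^d$-valued form $\alpha=q\,d\nu\in H^1_\gamma$. Since $D_w\,d\nu=0$ and $\mathfrak F_0\,d\nu=-m\,d\nu$,
$$Q(\alpha)=n|S|\int\big(q_s^2+m(w^2-1)q^2\big)\rho\,ds .$$
Differentiating (2.3) gives $\mathcal Dq=(3mw^2-m+r^2)q$. Therefore
$$Q(\alpha)=-n|S|\int(2mw^2+r^2)\,q^2\rho\,ds<0.$$

To pass from $Q$ to $H$, note that $W$ has no nonzero parallel $\mathbb R^d$-valued section. So $D^\dagger D$, which has compact resolvent and domain $H^2_\gamma$, is invertible on such sections. The form $\alpha'=\alpha-D(D^\dagger D)^{-1}D^\dagger\alpha$ lies in $H^1_\gamma\cap\ker D^\dagger$. The quadratic form of $H$ at $\alpha'$ equals $Q(\alpha')=Q(\alpha)<0$. Hence $H$ has a negative eigenvalue on $\mathbb R^d$-valued forms. ∎
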